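\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\hspace{0.1in}\rule{1.5mm}{3.5mm}}
\newcommand{\proof}{\smallskip\noindent{\it Proof.} }
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\def\e{\varepsilon}
\def\cG{\mathcal{G}}
\def\cP{\mathcal{P}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cS{\mathcal{S}}
\def\bE{\mathbb{E}}

\begin{document}
\title{Property testing in planar graphs of unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Every property of bounded degree planar graphs can be
tested with a constant number of queries. Without a degree bound,
polylogarithmically many queries were known to suffice for forests and
outerplanar graphs, and the planar case was open. We prove that the hardest
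property of $n$-vertex planar graphs has query complexity
$n/\log^{(\Theta(1/\e))}n$, where $\log^{(k)}$ is the $k$ times iterated
logarithm and $\e$ is the distance parameter. Even isomorphism testing needs
$\sqrt n/\log n$ queries. For a proper minor-closed class with $2$-connected
excluded minors the only other possible answer is $\Theta(\log n)$, and it
occurs exactly when some $K_{2,t}$ is excluded.

\tableofcontents

\section{Introduction}
\subsection{Bounded degree graphs}
We study how many queries it takes to test an arbitrary property of a planar
graph. Let us fix the model first. The input is a simple graph $G$ on
$[n]=\{1,\dots,n\}$, given by adjacency lists, and $n$ is known. A {\bf query}
asks for the degree of a vertex, for the $i$-th entry in the list of a vertex,
or whether two vertices are adjacent. Our algorithms use only the first two
kinds of query, and our lower bounds allow all three. We do not restrict the
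running time.

The {\bf edit distance} $\Delta(G,H)$ is the least number of edge insertions
and deletions that make $G$ isomorphic to $H$, isolated vertices being
disregarded. It satisfies the triangle inequality and is subadditive under
disjoint unions. If both graphs have $n$ vertices, the minimum is attained by
a bijection between the vertex sets. A {\bf property} $\cP$ is a set of graphs
closed under isomorphism. The graph $G$ is {\bf $\e$-far} from $\cP$ if
$\Delta(G,H)>\e n$ for all $n$-vertex graphs $H\in\cP$. Suppose that the input
belongs to a class $\cG$.
\begin{itemize}
\item An {\bf $\e$-tester} for $\cP$ accepts with probability at least $2/3$
if $G\in\cP$, and rejects with probability at least $2/3$ if $G$ is $\e$-far
from $\cP$.
\item An {\bf $\e$-learner} outputs a graph $H$ such that
$\Delta(G,H)\leq\e n$ with probability at least $2/3$.
\end{itemize}
Let $Q_\cG(n,\e)$ be the least $q$ such that every property has an $\e$-tester
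making at most $q$ queries on the $n$-vertex members of $\cG$. An
$\e/2$-learner gives an $\e$-tester for every $\cP$: accept if the output is
within $\e n/2$ of an $n$-vertex member of $\cP$.

Elek \cite{E} showed that a bounded degree graph of subexponential growth can
be cut, by deleting few edges, into small pieces whose frequencies are
governed by the local statistics of the graph. A parameter can then be
estimated by sampling and by evaluating it on the pieces. Such decompositions
were also used by Benjamini, Schramm and Shapira \cite{BSS}, and they were
computed locally by Hassidim, Kelner, Nguyen and Onak \cite{HKNO}. Newman and
Sohler \cite{NS} went on to prove that $Q_\cG(n,\e)$ is bounded in $n$ for
every hyperfinite class of bounded degree, in particular for bounded degree
planar graphs.

\subsection{Graphs of unbounded degree}
A star cannot be cut into small pieces by deleting few edges, so the method
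does not apply directly when the degrees are unbounded. Kusumoto and Yoshida
\cite{KY} proved that isomorphism, and in fact every property, of forests is
testable with polylogarithmically many queries. They also proved that
isomorphism needs $\Omega(\sqrt{\log n})$ queries. Babu, Khoury and Newman
\cite{BKN} extended the upper bound to outerplanar graphs. Ito \cite{I}
obtained a constant bound for a class of scale-free multigraphs.

For planar graphs, constant query testers are known for special properties.
These include the exclusion of finitely many subgraphs \cite{CS} and, more
generally, monotone properties \cite{EN}. See \cite{HKMPV,LLNR} for recent work
on larger classes. The papers \cite{KY,BKN} leave open the following question.
\begin{quote}
Is every property of planar graphs testable with polylogarithmically many
queries? Is this true at least for isomorphism?
\end{quote}
Both answers are negative. We are not aware of an earlier lower bound for
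these problems beyond that of \cite{KY}, or of an earlier $o(n)$ upper bound
for arbitrary properties.

\subsection{Separable graph classes}
We call a class $\cG$ {\bf separable} if it is closed under subgraphs and has
strongly sublinear separators. That is, there are $c_0>0$ and $0<\beta<1$ such
that from every $m$-vertex member one can remove at most $c_0m^{1-\beta}$
vertices so that no component has more than $2m/3$ vertices. A {\bf depth-$r$
minor} is obtained from a subgraph by contracting disjoint connected subgraphs
of radius at most $r$. We use the following two theorems.
\begin{itemize}
\item Every proper minor-closed class is separable (Alon, Seymour and Thomas
\cite{AST}).
\item For every separable class there is a polynomial $\nabla$ such that each
depth-$r$ minor $\Gamma$ of a member satisfies
$|E(\Gamma)|\leq\nabla(r)|V(\Gamma)|$ (Dvo\v r\'ak and Norin \cite{DN}).
\end{itemize}
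We put $c=\max(1,\nabla(0))$. Thus an $m$-vertex member has at most $cm$ edges.

\subsection{Thick forests}
A {\bf thick edge} of {\bf width} $w\geq2$ between $u$ and $v$ consists of $w$
new vertices, each adjacent to $u$ and $v$ only. We call these the {\bf middle}
vertices, and we call $u,v$ the {\bf ends}. A {\bf thick forest} is obtained
from a forest by replacing each edge with a thick edge. Its nontrivial blocks
are of the form $K_{2,w}$, so it is planar and has treewidth at most two. It is
even $2$-outerplanar: in the obvious drawing, only middle vertices are missing
from the outer face.

\subsection{Isomorphism and excluded minors}
In Section \ref{siso} we show that testing isomorphism to a fixed thick forest
can take $\sqrt n/\log n$ queries (Theorem \ref{iso}). In Section \ref{sk2t} we
learn graphs with no $K_{2,t}$ minor using $O(\log n)$ queries (Theorem
\ref{logar}). This contains the upper bounds for forests and outerplanar
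graphs, and it replaces the polylogarithm by the optimal order of magnitude. As
a consequence we get a dichotomy for minor-closed classes with $2$-connected
excluded minors (Theorem \ref{dich}).

\subsection{The main theorem}
Let us see what survives of the idea of counting pieces. Cut the subgraph
spanned by the vertices of degree at most $D$ into small pieces, and call the
vertices of degree greater than $D'$ hubs. Regard the {\it names} of the
adjacent hubs as part of the type of a piece. There are only $O(n/D')$ hubs.
If $D'$ is much larger than $D$, it turns out that there are far fewer than
$n$ types, and their frequencies can be learned by sampling. This accounts for
almost all edges, provided that few edges meet the vertices whose degrees lie
between $D$ and $D'$. Such a gap can be found among $O(1/\e)$ consecutive
candidates, each of which costs a bounded number of exponentials.

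The resulting saving is only an iterated logarithm. Our main theorem says that
this is the true answer. All logarithms are to base $2$, and $\log^{(k)}$
denotes the $k$-th iterate.

\begin{theorem}\label{main}
\begin{description}
\item{(a)} For every separable class $\cG$ there is a constant $C$ with the
following property. For $0<\e<1$ and all large $n$, the $n$-vertex members of
$\cG$ have an $\e/2$-learner making at most
$n/\log^{(\lceil C/\e\rceil)}n$ queries. In particular
$$Q_\cG(n,\e)\leq\frac{n}{\log^{(\lceil C/\e\rceil)}n}\,.$$
\item{(b)} Let $\cG$ contain all thick forests, let $k\geq1$ and let
$0<\e\leq 1/(8k+48)$. Then for all large $n$
$$Q_\cG(n,\e)\geq\frac{n}{\log^{(k)}n}\,.$$
\end{description}
\end{theorem}
Both parts apply to planar graphs, to graphs of treewidth at most two and to
$K_h$-minor-free graphs with $h\geq4$. For (a) we combine the method of
\cite{E,HKNO} with the separation of high and low degrees used in
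\cite{KY,BKN}. For (b) we put a layer of thick edges into each of
$\Omega(1/\e)$ gaps, and we let the layers carry a repeatedly concatenated
code.

\section{Pieces and hubs}\label{spieces}
In this section we fix a separable class $\cG$ and $0<\e<1$, and we put
$\gamma=\e/16$. Implied constants may depend on $\cG$ and $\e$. For an integer
$D\geq2$ let
$$K=\left\lceil(8c_1D/\gamma)^{1/\beta}\right\rceil,\qquad
c_1=\frac{c_0}{1-(2/3)^\beta}\,.$$
A quantity depending on $D$ is {\bf moderate} if it is at most $2^{2^{D^s}}$
for some $s=s(\cG,\e)$. Sums and products of two moderate quantities are
moderate. A moderate quantity is less than $2^{2^{2^D}}$ once $D$ is large.

\subsection{A local partition}
The first lemma is the standard argument of Lipton and Tarjan \cite{LT}.
\begin{lemma}\label{hyper}
If $F\in\cG$ has maximum degree at most $D$, then one can delete at most
$\gamma|V(F)|/8$ edges so that all components have at most $K$ vertices.
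\end{lemma}
\proof While there is a component with $m>K$ vertices, remove a separator from
it and charge $c_0m^{-\beta}$ to each of its vertices. The successive
components containing a given vertex shrink by a factor of at least $3/2$, so
the vertex is charged at most $c_1K^{-\beta}$ in total. Hence at most
$c_1K^{-\beta}|V(F)|$ vertices are removed. Instead of removing them, delete
the edges incident to them. \qed

\medskip
The next lemma is a crude form of the partition oracle of \cite{HKNO}. We
include a proof, since we need to control the dependence on $D$.
\begin{lemma}\label{local}
There is a randomized rule that partitions the vertex set of any $F\in\cG$ of
maximum degree at most $D$ into connected sets of size at most $K$, called
{\bf pieces}, such that
\begin{itemize}
\item the expected number of edges between different pieces is at most
$\gamma|V(F)|$;
\item the piece of $v$ is determined by the ball of radius $R$ around $v$ and
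by independent random choices made at its vertices, where $D^R$ is moderate.
\end{itemize}
\end{lemma}
\proof We remove pieces in rounds. Let $F'$ be the subgraph induced on the
vertices that remain at the start of a round. Call a set $A$ {\bf good} if it
is connected in $F'$, $|A|\leq K$, and at most $\gamma|A|/2$ edges of $F'$
leave it. Apply Lemma \ref{hyper} to $F'$. The numbers of edges leaving the
resulting components add up to at most $\gamma|V(F')|/4$. So at least half of
the vertices of $F'$ lie in good sets.

A ball of radius $2K$ has at most $b=D^{2K+1}$ vertices. Mark each vertex
independently with probability $1/(2b)$. Suppose that $v$ lies in a good set
and is the only marked vertex in its $2K$-ball in $F'$. Then $v$ selects the
lexicographically first good set containing it. The selected sets are
disjoint; they become pieces and are removed. A vertex lying in a good set
makes a selection with probability at least $1/(4b)$. Therefore each round
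multiplies the expected number of remaining vertices by at most $1-1/(8b)$.

After $\rho=\lceil8b\ln(2D/\gamma)\rceil$ rounds, the expected number of
remaining vertices is at most $\gamma|V(F)|/(2D)$. Make them one-point pieces.
An edge between two pieces either leaves a good set in the round when that set
is selected, or joins two vertices that remain at the end. Each of these two
kinds contributes at most $\gamma|V(F)|/2$ in expectation.

What happens to $v$ in a round depends only on the marks and the remaining
vertices within distance $3K$ of $v$. So we can take $R=3K\rho$, and $\log R$
is bounded by a polynomial in $D$. \qed

\subsection{The reduced graph}\label{sred}
Let $\ell=\lceil2c/\gamma\rceil$. Let $D_0$ be an integer that is sufficiently
large in terms of $\cG$ and $\e$, and put
$$D_{i+1}=2^{2^{2^{D_i}}}\qquad(0\leq i<\ell)\,.$$
Consider an $n$-vertex graph $G\in\cG$. Having chosen an index $i<\ell$, we
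write $D=D_i$ and $D'=D_{i+1}$. A vertex is {\bf low} if its degree is at most
$D$, and it is a {\bf hub} if its degree exceeds $D'$. The set $U$ of hubs
satisfies
\begin{equation}\label{fewhubs}
|U|\leq 2cn/D'\,.
\end{equation}
We apply Lemma \ref{local} to the subgraph induced on the low vertices. The
{\bf reduced graph} $G^*$ consists of the edges inside the pieces and the edges
between pieces and hubs.

\begin{proposition}\label{reduce}
With $O(D_\ell^2)$ queries one can choose $i$ so that, with probability at
least $0.89$,
$$\Delta(G,G^*)\leq14\gamma n\,.$$
Afterwards, a moderate number of queries suffices to find the piece of any low
vertex and all edges of $G^*$ meeting that piece.
\end{proposition}
\proof Let $\sigma_in$ be the sum of those degrees that lie in
$(D_i,D_{i+1}]$. Since $\sum_i\sigma_i\leq2c$, some $\sigma_i$ is at most
$\gamma$. Sample the degrees of $\lceil100\ell D_\ell^2/\gamma^2\rceil$ random
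vertices. By Chebyshev's inequality, with probability at least $0.99$ this
estimates every $\sigma_i$ to within $\gamma$. In that case the index with the
least estimate satisfies $\sigma_i\leq3\gamma$.

So at most $3\gamma n$ edges meet a vertex that is neither low nor a hub. By
(\ref{fewhubs}), at most $c|U|\leq\gamma n$ edges join two hubs. By Markov's
inequality, with probability at least $0.9$ at most $10\gamma n$ edges join
different pieces. All other edges belong to $G^*$.

To find a piece we explore a ball of radius $R$ among the low vertices. This
takes $O(D^{R+2})$ queries, including the degree queries at the neighbours of
the ball. The random choices at the vertices are made once and for all. \qed

\subsection{Counting neighbourhoods}
For a piece $A$ let $N(A)$ be the set of hubs adjacent to $A$. The following
type of estimate is well known in the theory of sparse graphs; see
\cite{Gaj}.
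\begin{lemma}\label{nbhd}
The number of different sets $N(A)$ is at most
$1+\big(\nabla(K)+4^{\nabla(K)}\big)|U|$. If $G$ has no $K_{2,t}$ minor, then at
most $t\nabla(K)|U|$ pieces satisfy $|N(A)|\geq2$.
\end{lemma}
\proof We build a graph $\Gamma$ on $U$ by going through the pieces. Whenever
$N(A)$ contains two hubs that are not yet joined, we join one such pair and
say that $A$ is spent. Contracting each spent piece into one of its two hubs
shows that $\Gamma$ is a depth-$K$ minor of $G$. So $\Gamma$ has at most
$\nabla(K)|U|$ edges, and at most this many pieces are spent.

Every subgraph of $\Gamma$ has a vertex of degree at most $2\nabla(K)$. Hence
$\Gamma$ has at most $4^{\nabla(K)}|U|$ nonempty cliques. If $A$ is not spent,
then $N(A)$ is empty or a clique. This proves the first claim.

If $|N(A)|\geq2$, then $N(A)$ contains an edge of $\Gamma$. If $t$ pieces are
adjacent to both ends of the same edge, they give a $K_{2,t}$ minor. This
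proves the second claim. \qed

\subsection{Empirical distributions}
\begin{lemma}\label{emp}
Let $p$ be a distribution on at most $S$ points, and let $\hat p$ be the
empirical distribution of $m$ independent samples. Then
$\bE\|\hat p-p\|_1\leq\sqrt{S/m}$. If $m\geq100S/\theta^2$, then
$\|\hat p-p\|_1\leq\theta$ with probability at least $0.9$.
\end{lemma}
\proof We have $\bE|\hat p(x)-p(x)|\leq\sqrt{p(x)/m}$ for each point $x$. Apply
the Cauchy--Schwarz inequality and then Markov's inequality. \qed

\section{Encoding words by thick forests}\label{scode}
The goal of this section is to construct very many thick forests that are
pairwise far apart, although each query reveals little about them. We use
concatenation of codes \cite{F}, storing the position of each symbol together
with the symbol. For other ways of embedding strings robustly into unlabelled
graphs see \cite{GW}.

\subsection{Trees with small overlaps}
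Fix positive integers $d$ and $a_d$. For $j=d,\dots,1$ put
$a_{j-1}=\lceil\log a_j\rceil$, and assume that $a_0\geq9d$. Let
$$M_j=\lceil8da_j/a_{j-1}\rceil,\qquad L_0=1,\qquad L_j=M_jL_{j-1},\qquad
T=4^{a_0}\,.$$
Since $a_j\geq a_{j-1}\geq9d$, we have
$8\leq M_j\leq9da_j/a_{j-1}\leq a_j\leq2^{a_{j-1}}$. It follows that
\begin{equation}\label{sizes}
L_d\leq(9d)^da_d\,.\qquad\mbox{Also}\quad T\leq4a_1^2\,.
\end{equation}

\begin{lemma}\label{gv}
For $1\leq j\leq d$ there are $4^{a_j}$ words of length $M_j$ over the alphabet
$[2^{a_{j-1}}]$ such that any two agree in at most $M_j/(2d)$ places.
\end{lemma}
\proof This is the Gilbert--Varshamov argument. Write $a=a_{j-1}$ and $M=M_j$.
A given word agrees in more than $M/(2d)$ places with at most
$2^M2^{aM-aM/(2d)}$ words. So a greedy choice yields at least
$2^{aM/(2d)-M}\geq2^{aM/(4d)}\geq4^{a_j}$ words. \qed

\medskip
We now define families $\cC_0,\dots,\cC_d$ of rooted trees whose leaves have
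labels from $[T]$. The family $\cC_j$ has $4^{a_j}$ members, which we index
arbitrarily by the pairs in $[2^{a_j}]\times[2^{a_j}]$.
\begin{itemize}
\item $\cC_0$ consists of the $T$ labelled one-point trees.
\item $\cC_j$ has one member for each word $w$ of Lemma \ref{gv}. Its root has
$M_j$ children, and the subtree at the $i$-th child is the member of
$\cC_{j-1}$ with index $(i,w_i)$.
\end{itemize}
All members of $\cC_j$ have the same shape, with $L_j$ leaves. The leaves are
on {\bf level} $0$ and the root is on level $j$.

Let $\pi$ be an injective map defined on the nodes of a labelled rooted forest,
and suppose that a second such forest is given. We say that a leaf $x$ is
{\bf preserved} if $\pi(x)$ is a leaf of the second forest with the same label,
and $\pi$ maps the successive ancestors of $x$ to the successive ancestors of
$\pi(x)$.

\begin{lemma}\label{overlap}
For two different members of $\cC_j$, any injective map preserves at most
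$jL_j/(2d)$ leaves.
\end{lemma}
\proof We use induction, the case $j=0$ being clear. Consider a child of the
root of the first tree that has a preserved leaf below it. This child is mapped
to a child of the root of the second tree. If the two subtrees are the same
member of $\cC_{j-1}$, then they have the same index $(i,w_i)$, so the two
words agree in the place $i$. This happens for at most $M_j/(2d)$ children.
Each of the other children has at most $(j-1)L_{j-1}/(2d)$ preserved leaves
below it. The total is at most $L_j/(2d)+(j-1)L_j/(2d)$. \qed

\subsection{The thick forest of a list}\label{slist}
Let $W$ be a positive multiple of $W_0=2^{T+2}$. Let $\xi=(\xi_1,\dots,\xi_M)$
be a list of members of $\cC_d$, with repetitions allowed, and let $L=ML_d$ be
the total number of leaves. We turn the disjoint union of these trees into a
thick forest $G(\xi)$ as follows.
\begin{itemize}
\item Each edge between the levels $j$ and $j-1$ is replaced by a thick edge of
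width $WL_{j-1}$.
\item A leaf $x$ with label $s$ receives $W/2^{s+1}$ new vertices, its
{\bf tips}. Each tip is joined to $x$ by a thick edge of width $2^{s+1}$.
\end{itemize}
All widths are at least $4$, and two different widths differ by a factor of at
least $2$.

We name the vertices in the same way for all lists of length $M$. The trees
have a common shape, so their nodes and the middle vertices between them can be
given fixed names. For each leaf we reserve $W$ middle vertices and $W/4$
potential tips. If the label is $s$, then the $i$-th middle vertex is joined to
the tip number $\lceil i/2^{s+1}\rceil$, and the unused tips stay isolated.
Altogether we use at most
$$(d+1)WL+WL/4+2L\leq(d+2)WL$$
vertices. For $n\geq(d+2)WL$ we add isolated vertices to get a graph on $[n]$,
and we sort the adjacency lists. With these conventions,
\begin{equation}\label{onelabel}
\mbox{the answer to any query depends on the label of at most one leaf.}
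\end{equation}

\subsection{The edit distance of thick forests}
\begin{proposition}\label{far}
Let $\xi$ and $\xi'$ be lists of length $M$. If $\theta M$ entries of $\xi$ do
not occur in $\xi'$, then
$$\Delta(G(\xi),G(\xi'))\geq\theta WL/4\,.$$
\end{proposition}
\proof Write $G=G(\xi)$ and $G'=G(\xi')$. Let $\pi$ be a bijection attaining
the distance $\Delta=\Delta(G,G')$. For a thick edge $e$ of $G$ with ends $u,v$
and width $w(e)$, let $w'(e)$ be the number of common neighbours of $\pi(u)$
and $\pi(v)$ in $G'$. If $w'(e)\geq3$, then $\pi(u)$ and $\pi(v)$ are the ends
of a thick edge of width $w'(e)$. We say that $e$ is {\bf kept} if
$w'(e)=w(e)$.

\begin{lemma}\label{kept}
The thick edges that are not kept have total width at most $2\Delta$.
\end{lemma}
\proof If $w'(e)<w(e)$, then at least $w(e)-w'(e)$ middle vertices of $e$ lie
on an edge that is not mapped to an edge. If $w'(e)>w(e)$, then at least
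$w'(e)-w(e)$ middle vertices of the corresponding thick edge of $G'$ lie on an
edge that is not the image of an edge. Different thick edges have no edge in
common, so $\sum_e|w(e)-w'(e)|\leq\Delta$.

If $e$ is not kept, then $w'(e)$ is at most $2$ or is another width. In both
cases $|w(e)-w'(e)|\geq w(e)/2$. \qed

\medskip
Choose uniformly one of the $WL$ middle vertices lying between a leaf and a
tip. Follow the chain of thick edges from this tip, through its leaf $x$, up to
the root. The leaf $x$ is uniformly distributed, and the chain contains a given
thick edge $e$ with probability $w(e)/(WL)$. By Lemma \ref{kept}, the whole
chain is kept with probability at least $1-2\Delta/(WL)$.

Suppose that the chain is kept, and let $s$ be the label of $x$. The image of
the chain has the successive widths
$$2^{s+1},\ W,\ WL_1,\ \dots,\ WL_{d-1}\,.$$
Thick edges of the first two widths meet only at leaves with label $s$, so
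$\pi(x)$ is such a leaf. At a node on level $j$, the only thick edge of width
$WL_j$ leads to the parent. Hence $x$ is preserved. We conclude that at most
$2\Delta/W$ leaves are not preserved.

On the other hand, the preserved leaves of one tree are all mapped into a
single tree. By Lemma \ref{overlap}, in an entry of $\xi$ that does not occur
in $\xi'$ at least half of the leaves are not preserved. Therefore
$\theta L/2\leq2\Delta/W$, and the proposition follows. \qed

\subsection{Hard properties}
The next lemma is a counting argument in the manner of \cite{GGR}.
\begin{lemma}\label{count}
Let $n$ be large, and let $\cF$ be a family of $N\geq(\log n)^4$ graphs on
$[n]$ with fixed adjacency lists and pairwise distances greater than $\e n$.
Suppose that each query has at most $A$ different answers on $\cF$, where
$A\geq2$. Then there is a property for which every $\e$-tester needs at least
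$\log N/(2\log A)$ queries on inputs from $\cF$.
\end{lemma}
\proof For $\cS\subseteq\cF$ consider the property of being isomorphic to a
member of $\cS$. An $\e$-tester for it decides membership in $\cS$ on inputs
from $\cF$, with error probability at most $1/3$. Suppose that for every $\cS$
there is such a tester making at most $q$ queries, where $A^q<\sqrt N$.

By Hoeffding's inequality, the majority vote of $r=\lceil20\ln N\rceil$
independent runs errs on a given input with probability less than $1/N$. So the
random choices can be fixed in such a way that the vote is correct on all of
$\cF$. Thus $\cS$ is determined by $r$ decision trees of depth at most $q$.

Such a tree is specified by writing a query or a verdict at each node of the
complete $A$-ary tree of depth $q$. There are at most $2A^q$ nodes and at most
$4n^2$ choices at each. Hence
$$2^N\leq(4n^2)^{2r\sqrt N}\,.$$
This gives $\sqrt N=O(\log N\log n)=O(N^{1/4}\log N)$, which is false for large
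$n$. \qed

\section{The proof of Theorem \ref{main}}
{\bf Part (a).} We first construct an $\e$-learner. Use the notation of Section
\ref{spieces} with
$$D_0=\lceil\log^{(3\ell+2)}n\rceil\,.$$
For large $n$ we have $D_0\leq\log^{(3\ell+1)}n$, and hence
$D_\ell\leq\log n$. So Proposition \ref{reduce} chooses $D$ and $D'$ with
$O(\log^2n)$ queries.

Say that the pieces $A$ and $A'$ have the same {\bf type} if there is an
isomorphism $G[A]\to G[A']$ under which corresponding vertices are adjacent to
the very same hubs. Let $m_\tau$ be the number of pieces of type $\tau$, and
let $v_\tau$ be their size. The numbers $m_\tau$ determine $G^*$ up to
isomorphism and isolated vertices.

Since $|N(A)|\leq KD$, at most $K2^{K^2}2^{K^2D}$ types share a given set
$N(A)$. By Lemma \ref{nbhd} and (\ref{fewhubs}), the number of types present in
$G$ is less than
$$S=\Lambda_1\,(1+n/D')\,,$$
where $\Lambda_1$ is a moderate quantity known to the algorithm.

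Pick a uniformly random vertex. Record the type of its piece if the vertex is
low, and record a blank otherwise. The type $\tau$ appears with probability
$p(\tau)=m_\tau v_\tau/n$. Repeat this $O(SD^2)$ times. By Lemma \ref{emp}, with
probability at least $0.9$ the empirical distribution satisfies
$\|\hat p-p\|_1\leq\gamma/D$.

Let $\hat m_\tau$ be an integer nearest to $\hat p(\tau)n/v_\tau$. As $m_\tau$
is an integer,
$$|\hat m_\tau-m_\tau|\leq2\,|\hat p(\tau)-p(\tau)|\,n/v_\tau\,.$$
The learner outputs the graph $H$ that has $\hat m_\tau$ pieces of each type
$\tau$, attached to the hubs named in $\tau$. A piece of type $\tau$ meets at
most $Dv_\tau$ edges. Therefore
$$\Delta(G^*,H)\leq\sum_\tau|\hat m_\tau-m_\tau|\,Dv_\tau\leq2\gamma n\,.$$
Together with Proposition \ref{reduce}, this gives
$\Delta(G,H)\leq16\gamma n=\e n$ with probability at least $0.79$.

Each sample costs a moderate number of queries. So the sampling costs at most
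$\Lambda_2(1+n/D')$ queries, where $\Lambda_2$ is moderate. For large $n$ we
have $\Lambda_2\leq D'/(2D)$ and $D'\leq\log n$. The total number of queries is
thus at most
$$\frac{n}{2D_0}+O(\log^2n)\leq\frac{n}{\log^{(3\ell+2)}n}\,.$$
Finally replace $\e$ by $\e/2$. Then $\ell=\lceil64c/\e\rceil$, so
$3\ell+2\leq200c/\e$ and we can take $C=200c$.

\medskip\noindent
{\bf Part (b).} Put $\lambda=\log^{(k+1)}n$, and apply Section \ref{scode} with
$$d=k+4,\qquad a_d=\lceil n/\lambda\rceil,\qquad M=1\,.$$
For large $n$ we have $a_0\geq9d$ and $a_j\leq2\log^{(d-j)}n$ for all $j$. In
particular $a_1\leq2\log\log\lambda$ and $a_0\leq\lambda$. By (\ref{sizes}),
$$W_0\leq2^{16(\log\log\lambda)^2+2}=o(\lambda),\qquad L_d=O(n/\lambda)\,.$$
Hence $(d+2)W_0L_d\leq n$. Let $W$ be the largest multiple of $W_0$ such that
$(d+2)WL_d\leq n$. Then $WL_d>n/(2d+4)$.

Consider the $N=4^{a_d}$ graphs $G(\xi)$ with $\xi\in\cC_d$. By Proposition
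\ref{far}, their pairwise distances are at least
$$\frac{WL_d}{4}>\frac{n}{8k+48}\geq\e n\,.$$
By (\ref{onelabel}), each query has at most $T=4^{a_0}$ different answers on
these graphs. Lemma \ref{count} now gives a property that needs at least
$$\frac{a_d}{2a_0}\geq\frac{n}{2\lambda^2}\geq\frac{n}{2^\lambda}
=\frac{n}{\log^{(k)}n}$$
queries. \qed

\vskip0.2in\noindent
{\bf Remark:} Taking the union over $n$ of the properties in (b), we get a
single property that is hard for all large $n$. It comes from a counting
argument and is not explicit. The theorem also applies to parameter testing in
the sense of \cite{E}. Suppose that changing one edge changes a graph parameter
by $O(1/n)$. Evaluating it on an $n$-vertex graph nearest to the output of the
learner estimates it to within $O(\e)$, using $o(n)$ queries. An example is the
normalized edit distance from an arbitrary property. By (b), no bound
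$n^{1-\delta}$ with $\delta>0$ holds for all such parameters on planar graphs.

\section{Testing isomorphism}\label{siso}
\begin{theorem}\label{iso}
For every large $n$ there is an $n$-vertex thick forest $G_0$ such that every
$1/50$-tester for the property of being isomorphic to $G_0$ makes at least
$\sqrt n/\log n$ queries. This holds even if the input is known to be a thick
forest.
\end{theorem}
\proof We use a birthday argument of the kind applied to bounded degree graphs
in \cite{G}. Apply Section \ref{scode} with $d=3$, $a_3=\lceil\log n\rceil$ and
$W=W_0$. Here $a_1=O(\log\log\log n)$, so (\ref{sizes}) gives
$WL_3\leq(\log n)^{1+o(1)}$.

Let $M$ be the largest even integer with $5WL_3M\leq n$. Then $WL\geq n/6$ and
$M\geq n/(\log n)^{1+o(1)}$. Since $|\cC_3|\geq n^2$, we can fix a list $\xi$ of
$M$ different trees. Put $G_0=G(\xi)$, and consider two random lists of length
$M$.
\begin{itemize}
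\item The list $\xi'$ is a uniformly random rearrangement of $\xi$.
\item The list $\xi''$ is obtained by choosing $M/2$ entries of $\xi$ uniformly
at random, taking each of them twice, and arranging them uniformly at random.
\end{itemize}
The graph $G(\xi')$ is isomorphic to $G_0$. By Proposition \ref{far},
$$\Delta(G_0,G(\xi''))\geq WL/8\geq n/48\,.$$
So the acceptance probabilities of a tester on these two random inputs differ
by at least $1/3$.

By (\ref{onelabel}), a query can be answered by revealing one entry of the
list. Suppose that $i$ entries have been revealed and that they are all
different. In $\xi'$, a new entry is uniform among the $M-i$ unseen trees of
$\xi$. In $\xi''$, it repeats an earlier entry with probability $i/(M-i)$.
Otherwise, by symmetry, it is again uniform among the unseen trees.

Hence two runs with $q$ queries can be coupled so that they differ with
probability at most
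$$\sum_{i<q}\frac{i}{M-i}\leq\frac{q^2}{2(M-q)}\,.$$
This is less than $1/3$ if $q\leq\sqrt M/2$. For large $n$ we have
$\sqrt M/2\geq\sqrt n/\log n$, and the theorem follows. \qed

\vskip0.2in\noindent
{\bf Remark:} The same lower bound holds for testing whether two unknown planar
graphs are isomorphic. Learning both graphs solves that problem with $o(n)$
queries. We do not determine its exact complexity.

\section{Excluding $K_{2,t}$}\label{sk2t}
\subsection{Learning with logarithmically many queries}
\begin{theorem}\label{logar}
For fixed $t$ and $0<\e<1$, the graphs with no $K_{2,t}$ minor have an
$\e$-learner making $O(\log n)$ queries.
\end{theorem}
\proof Apply Section \ref{sred}, taking for $D_0$ a sufficiently large
constant. Then $D$, $D'$, $K$ and the cost of finding a piece are all bounded
independently of $n$.

Call a piece {\bf free} if $N(A)$ is empty, and call it a {\bf petal} if
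$|N(A)|=1$. By Lemma \ref{nbhd} and (\ref{fewhubs}), the other pieces meet at
most $t\nabla(K)|U|KD\leq\gamma n$ edges. Delete these edges from $G^*$ and
call the result $G^{**}$. Apart from isolated vertices, it is a disjoint union
of free pieces and {\bf flowers}. A flower is a hub together with its petals.

The {\bf kind} of a petal is its isomorphism class, with the neighbours of the
hub distinguished. Let $\cK$ be the finite set of isomorphism classes of
connected graphs on at most $K$ vertices with a nonempty set of distinguished
vertices. For a hub $u$ define $x(u)\in\mathbb{R}^\cK$ by letting $x_\tau(u)$ be
the number of edges from $u$ to petals of kind $\tau$. Write $|\cdot|$ for the
$\ell^1$-norm. A petal meets at most $K^2$ edges. So the flowers at two hubs
$u,u'$, possibly in different graphs, are at edit distance at most
\begin{equation}\label{flower}
K^2\,|x(u)-x(u')|\,.
\end{equation}

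A {\bf model} is an $n$-vertex graph with a given decomposition into free
pieces, flowers and further isolated vertices, together with integers
$\delta(u)$ at the hubs such that
$$\max(1,|x(u)|)\leq\delta(u)\leq n,\qquad\sum_u\delta(u)\leq2cn\,.$$
All pieces of a model are required to have at most $K$ vertices. The graph
$G^{**}$ with $\delta(u)=\deg_G(u)$ is a model.

Put $\eta=\gamma/(20cK^2)$ and $h=\lceil|\cK|/\eta^2\rceil$. We define the random
{\bf sketch} $z(u)$ of a hub $u$. Take $h$ independent samples, each equal to
$\tau\in\cK$ with probability $x_\tau(u)/\delta(u)$ and blank otherwise. Let
$y_\tau$ be the proportion of samples equal to $\tau$. Then $z(u)$ is the vector
$y$ multiplied by the largest integer power of $1+\eta$ not exceeding
$\delta(u)$. The estimate in Lemma \ref{emp} gives
$\bE|y-x(u)/\delta(u)|\leq\eta$, and therefore
\begin{equation}\label{sketch}
\bE\,|z(u)-x(u)|\leq2\eta\,\delta(u)\,.
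\end{equation}

The {\bf record} of a model is obtained by choosing a uniformly random vertex
$v$.
\begin{itemize}
\item If $v$ lies in a free piece, record the isomorphism class of the piece.
\item If $v$ lies in a petal and is adjacent to its hub $u$, record a fresh
sketch $z(u)$.
\item Otherwise record a blank.
\end{itemize}
There are only $O(\log n)$ possible records. A record of $G^{**}$ can be sampled
with $O(1)$ queries to $G$. Indeed, to make a sketch we query the degree of $u$
and find the pieces of $h$ random neighbours of $u$.

The following lemma says that the distribution of the record almost determines
the model.

\begin{lemma}\label{compare}
If the record distributions $p,p'$ of two models $F,F'$ satisfy
$\|p-p'\|_1\leq2\eta$, then $\Delta(F,F')\leq\gamma n$.
\end{lemma}
\proof The free pieces of a class $\tau$ cover $np(\tau)$ vertices of $F$, and
they have at most $K$ edges per vertex. So the unions of the free pieces of $F$
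and $F'$ are at distance at most $2\eta Kn$.

It remains to match the flowers. We ignore the hubs with $x(u)=0$. Below, $u$
runs over the hubs of $F$, $u'$ over the hubs of $F'$, and $z$ over the values
of sketches. Put
$$f(u,z)=|x(u)|\,\mbox{Prob}(z(u)=z)\,,$$
so that $\sum_uf(u,z)=np(z)$. Define $f'(u',z)$ similarly, and let
$$g(u,u',z)=\frac{f(u,z)f'(u',z)}{n\max(p(z),p'(z))}\,,$$
where $0/0=0$. Then $\sum_{u'}g(u,u',z)\leq f(u,z)$ and
$\sum_ug(u,u',z)\leq f'(u',z)$. With $X=\sum_u|x(u)|$ and
$X'=\sum_{u'}|x(u')|$ we also have
\begin{equation}\label{mass}
2\sum_{u,u',z}g(u,u',z)=2n\sum_z\min(p(z),p'(z))\geq X+X'-2\eta n\,.
\end{equation}

Let $\mu(u,u')=\max(|x(u)|,|x(u')|)$ and
$$\phi(u,u')=\sum_z\frac{g(u,u',z)}{\mu(u,u')}\,.$$
The row and column sums of $\phi$ are at most $1$, so $\phi$ is a fractional
matching. We estimate $|x(u)-x(u')|$ by $|x(u)-z|+|x(u')-z|$ and apply
(\ref{sketch}). This gives
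\begin{equation}\label{err}
\sum_{u,u'}\phi(u,u')|x(u)-x(u')|\leq
\sum_u\bE|z(u)-x(u)|+\sum_{u'}\bE|z(u')-x(u')|\leq8c\eta n\,.
\end{equation}

Give the pair $(u,u')$ the weight
$$\omega(u,u')=|x(u)|+|x(u')|-|x(u)-x(u')|\geq2\mu(u,u')-2|x(u)-x(u')|\,.$$
By (\ref{mass}) and (\ref{err}), the weight of $\phi$ is at least
$X+X'-18c\eta n$. A fractional matching in a bipartite graph is a convex
combination of matchings, so some matching has at least this weight.

For this matching, add $|x(u)-x(u')|$ over the matched pairs and add the norms
of the vectors at the unmatched hubs. The sum equals $X+X'$ minus the weight of
the matching, so it is at most $18c\eta n$. By (\ref{flower}), which also holds
when one of the flowers is empty,
$$\Delta(F,F')\leq2\eta Kn+18cK^2\eta n\leq\gamma n\,.\quad\qed$$

Now the learner samples $O(\log n)$ records of $G^{**}$. By Lemma \ref{emp},
with probability at least $0.9$ their empirical distribution $\hat p$ is within
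$\eta$ of the true one. The learner outputs a model $F$ whose record
distribution is nearest to $\hat p$ in $\ell^1$. On the above event this
distance is at most $\eta$, because $G^{**}$ is itself a model. Then
$\Delta(G^{**},F)\leq\gamma n$ by Lemma \ref{compare}. Hence, with probability
at least $0.79$,
$$\Delta(G,F)\leq14\gamma n+\gamma n+\gamma n=\e n\,.\quad\qed$$

\subsection{The dichotomy}
\begin{theorem}\label{dich}
Let $\cG$ be a proper minor-closed class whose minimal excluded minors are all
$2$-connected, and fix $0<\e\leq1/64$.
\begin{description}
\item{(a)} If $K_{2,t}\notin\cG$ for some $t$, then
$Q_\cG(n,\e)=\Theta(\log n)$.
\item{(b)} Otherwise, with $k=\lfloor1/(8\e)\rfloor-6$ and a constant $C$
depending only on $\cG$, for all large $n$
$$\frac{n}{\log^{(k)}n}\leq Q_\cG(n,\e)\leq
\frac{n}{\log^{(\lceil C/\e\rceil)}n}\,.$$
\end{description}
\end{theorem}
\proof A $2$-connected minor of a graph is a minor of one of its blocks. So
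$\cG$ contains all forests, and in case (b) it contains all thick forests. Thus
(b) follows from Theorem \ref{main}. The upper bound in (a) follows from
Theorem \ref{logar}. It remains to prove the lower bound for forests.

Let $J=\lfloor(\log n)/4\rfloor$, and let $B$ be the largest multiple of $4^J$
with $2JB\leq n$. Then $JB>n/4$ for large $n$. For each $j\in[J]$ reserve $B$
leaves and $B/2$ potential centres. Given a word $w\in\{0,1\}^J$, arrange the
$j$-th group of leaves into stars with $2^{2j-w_j}$ leaves each, in a fixed way
depending only on $w_j$. All other vertices are isolated. The answer to any
query depends on at most one bit of $w$.

By the Gilbert--Varshamov bound, there are at least $2^{J/6}$ words any two of
which differ in at least $J/4$ places. Take the forests of two such words $w$
and $w'$. If $w_j\neq w'_j$, then no vertex of the second forest has degree
$2^{2j-w_j}$, and all its nonzero degrees are powers of two. So under any
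bijection, the degree of each centre in the $j$-th group changes by at least
half of its value. These changes add up to at least $B/2$ for each such $j$.

One edit changes two degrees by one. The two forests are therefore at distance
at least $JB/16>n/64$. Lemma \ref{count} with $A=2$ gives
$Q_\cG(n,\e)\geq J/12$. \qed

\begin{thebibliography}{99}
\bibitem{AST} N. Alon, P. Seymour and R. Thomas, A separator theorem for
nonplanar graphs. {\sl J. Amer. Math. Soc.} {\bf 3} (1990).
\bibitem{BKN} J. Babu, A. Khoury and I. Newman, Every property of outerplanar
graphs is testable. {\sl APPROX/RANDOM} (2016).
\bibitem{BSS} I. Benjamini, O. Schramm and A. Shapira, Every minor-closed
property of sparse graphs is testable. {\sl Adv. Math.} {\bf 223} (2010).
\bibitem{CS} A. Czumaj and C. Sohler, A characterization of graph properties
testable for general planar graphs with one-sided error (it's all about
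forbidden subgraphs). {\sl FOCS} (2019).
\bibitem{DN} Z. Dvo\v r\'ak and S. Norin, Strongly sublinear separators and
polynomial expansion. {\sl SIAM J. Discrete Math.} {\bf 30} (2016).
\bibitem{E} G. Elek, Parameter testing in bounded degree graphs of
subexponential growth. {\sl Random Structures Algorithms} {\bf 37} (2010).
\bibitem{EN} L. Esperet and S. Norin, Testability and local certification of
monotone properties in minor-closed classes. arXiv:2202.00543.
\bibitem{F} G. D. Forney, {\sl Concatenated codes}. MIT Press (1966).
\bibitem{Gaj} J. Gajarsk\'y et al., Kernelization using structural parameters
on sparse graph classes. {\sl J. Comput. System Sci.} {\bf 84} (2017).
\bibitem{G} O. Goldreich, Testing isomorphism in the bounded-degree graph
model. {\sl ECCC} (2019).
\bibitem{GGR} O. Goldreich, S. Goldwasser and D. Ron, Property testing and its
connection to learning and approximation. {\sl J. ACM} {\bf 45} (1998).
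\bibitem{GW} O. Goldreich and A. Wigderson, Robustly self-ordered graphs:
constructions and applications to property testing. {\sl CCC} (2021).
\bibitem{HKNO} A. Hassidim, J. Kelner, H. Nguyen and K. Onak, Local graph
partitions for approximation and testing. {\sl FOCS} (2009).
\bibitem{HKMPV} S. Humeau, M. M. Kant\'e, D. Mock, T. Picavet and A. Vigny,
Testing $H$-freeness on sparse graphs, the case of bounded expansion.
arXiv:2511.10230.
\bibitem{I} H. Ito, Every property is testable on a natural class of scale-free
multigraphs. {\sl ESA} (2016).
\bibitem{KY} M. Kusumoto and Y. Yoshida, Testing forest-isomorphism in the
adjacency list model. {\sl ICALP} (2014).
\bibitem{LLNR} O. Lachish, A. Levi, I. Newman and F. Reidl, A characterization
of one-sided error testable graph properties in bounded degeneracy graphs.
arXiv:2604.04466.
\bibitem{LT} R. J. Lipton and R. E. Tarjan, Applications of a planar separator
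theorem. {\sl SIAM J. Comput.} {\bf 9} (1980).
\bibitem{NS} I. Newman and C. Sohler, Every property of hyperfinite graphs is
testable. {\sl SIAM J. Comput.} {\bf 42} (2013).
\end{thebibliography}
\end{document}
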